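# Germs and fixed vectors of representations of GL(*n*)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any non-Archimedean local field. We give an explicit formula for the local character expansion of an irreducible representation of $\mathrm{GL}_n(F)$ in terms of a simple character that it contains. Wild ramification is allowed. We deduce the best possible uniform bound for the dimension of the space of vectors fixed by a Moy–Prasad subgroup.

Throughout, $F$ is a non-Archimedean local field with residue field $\Bbbk$ of order $q$, and $G=\mathrm{GL}_n(F)$. Representations are smooth and complex. For a partition $\lambda$ of $n$, let $I_\lambda$ be induced from the trivial character of a parabolic subgroup $P_\lambda$ with blocks of sizes $\lambda_i$. On a small enough compact open subgroup, a representation $\pi$ of finite length agrees with a unique virtual representation $\sum c_\pi(\lambda)I_\lambda$. This is Howe's theorem [7], valid for all $F$ by [6] Theorem 1.3. We call
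$$g(\pi)=\sum_\lambda c_\pi(\lambda)h_\lambda\in S=\mathbb R[h_1,h_2,\dots],\qquad h_\lambda=\prod_i h_{\lambda_i},$$
the *germ* of $\pi$. The map $g$ is additive and turns parabolic induction into multiplication ([6] Theorem 1.5). Our first aim is to compute it.

By the Type and Intertwining Theorems of Bushnell and Henniart [2], an irreducible representation contains a simple character exactly when the factors of its cuspidal support have a common endo-class. This class is then that of the character. Let $\theta\in\mathscr C(\mathfrak a,\beta)$ be a simple character and put $E=F[\beta]$. In §1 we attach to $\beta$ an explicit ring endomorphism $\Phi_\beta$ of $S$. To $\pi$ containing $\theta$ we attach an element $g_0(\pi)\in S$, read off from a representation of a finite general linear group. We prove:

**Germ Theorem.** *If an irreducible representation $\pi$ of $G$ contains $\theta$, then*
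$$g(\pi)=\Phi_\beta\big(g_0(\pi)\big).$$
*Moreover, $\dim\pi^U=\sum c_\pi(\lambda)\dim I_\lambda^U$ for every Moy–Prasad subgroup $U=G_{x,t}$ with $t$ greater than the depth of $\pi$.*

This gives a closed formula for all essentially square-integrable representations (Corollary 1). These generate the Grothendieck ring, so all germs are determined.

Now let $\pi$ be any irreducible representation. Suppose its Zelevinsky multisegment [18] consists of segments of lengths $k_i$, based on cuspidal representations of groups $\mathrm{GL}_{n_i}(F)$. Let $\lambda(\pi)$ be the partition obtained by repeating each $k_i$ exactly $n_i$ times. It describes the wave front set of $\pi$ [11]. We prove:

**Dimension Theorem.** *For every irreducible representation $\pi$ of $G$ and every Moy–Prasad subgroup $U=G_{x,t}$ with $t>0$,*
$$\dim\pi^U\le\dim I_{\lambda(\pi)}^{\,U}.$$

For $K_N=1+\mathrm M_n(\mathfrak p_F^N)$ and $\lambda=\lambda(\pi)$, this reads
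$$\dim\pi^{K_N}\le |P_\lambda(\Bbbk)\backslash\mathrm{GL}_n(\Bbbk)|\;q^{(N-1)\dim G/P_\lambda}.$$
Equality holds when $\pi$ is unitarily induced from the trivial character of $P_\lambda$. So this is the optimal form of Bernstein's uniform admissibility theorem [1] for these subgroups. Uniform estimates in terms of Gelfand–Kirillov dimension, with unspecified constants, are due to Dalal, Gerbelli-Gauthier and Marshall [4].

The closest earlier work on germs assumes tame ramification. Murnaghan [12] expresses the germs of tame cuspidal representations through Shalika germs. Waldspurger [17] gave a recursion for the Shalika germs of tame elements, and Kivinen and Tsai [8] solved it using endomorphisms of the ring of symmetric functions. Our operators are modelled on theirs. That recursion descends through tame extensions and is not available in the wild case. We descend instead through the approximations to a simple stratum, and we do not use Shalika germs. The idea of varying a point of the building together with a depth comes from the homogeneity theorems of Waldspurger and DeBacker [5].

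## 1. The formula

Let $S_m$ be the component of $S$ of degree $m$, where $\deg h_k=k$ and $h_0=1$. Define $\epsilon_k,p_k\in S_k$ by
$$\sum_{k\ge0}\epsilon_kY^k=\Big(\sum_{k\ge0}(-1)^kh_kY^k\Big)^{-1}=\exp\sum_{k\ge1}p_kY^k/k .$$
The $p_k$ generate $S$ freely. Define ring endomorphisms by $\tau_l(p_k)=p_{lk}$ and $\nabla_q(h_k)=q^{\binom k2}h_k$. Let $w:S\to\mathbb R$ be the homomorphism with $w(h_1)=1$ and $w(h_k)=0$ for $k>1$. Thus $w(p_k)=1$.

For real $t>0$, set $\Delta_0^t=1$ and
$$\Delta^t_n=\sum_{\alpha}(-1)^{n-l}\,q^{\sum_j\alpha_j\lfloor(\alpha_1+\dots+\alpha_j)t\rfloor-\sum_{i=1}^n\lfloor it\rfloor}\,h_{\alpha_1}\cdots h_{\alpha_l},$$
where $\alpha=(\alpha_1,\dots,\alpha_l)$ runs over the compositions of $n$. Let $\Delta_n^{t-}$ be the value of $\Delta_n^{t-\varepsilon}$ for small $\varepsilon>0$. If $t=d/e$ in lowest terms, define $P_k^t\in S_{ke}$ by
$$\exp\sum_{k\ge1}(1-q^{-k})P^t_k\,Y^k/k=\frac{\sum_{k\ge0}\Delta^t_{ke}Y^k}{\sum_{k\ge0}q^{-k}\Delta^{t-}_{ke}Y^k}.\tag{1.1}$$
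For $f\ge1$, let $T=T(t,f;q)$ be the ring endomorphism of $S$ given by
$$T\big(\nabla_{q^f}^{\,d}\,p_k\big)=P^t_{fk},\qquad k\ge1.$$
Since $w(\Delta_n^t)=1$, we have $w(P_k^t)=1$ and so $w\circ T=w$. If $e=1$, then $\Delta^t_n=\Delta_n^{t-}=\nabla_q^d\epsilon_n$. In that case $P^d_k=\nabla_q^dp_k$ and $T=\nabla_q^d\,\tau_f\,\nabla_{q^f}^{-d}$.

We use the language of [2] and [3], and take $\beta=0$ when $\theta$ is trivial. Put $\gamma_0=\beta$ and $E_j=F[\gamma_j]$. Suppose $\gamma_{j-1}\notin F$. Let $\mathfrak A\subset\mathrm{End}_F(E_{j-1})$ be the hereditary order normalized by $E_{j-1}^\times$, and put $d_j=-k_0(\gamma_{j-1},\mathfrak A)$. Choose a simple stratum $[\mathfrak A,\cdot,d_j,\gamma_j]$ equivalent to $[\mathfrak A,\cdot,d_j,\gamma_{j-1}]$, by [3] (2.4.1); if $\gamma_{j-1}$ is minimal, take $\gamma_j=0$. The process stops with some $\gamma_s\in F$.

Let $q_j$ be the order of the residue field of $E_j$, and put
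$$e_j=\frac{e(E_{j-1}|F)}{e(E_j|F)},\qquad f_j=\frac{f(E_{j-1}|F)}{f(E_j|F)},\qquad t_j=\frac{d_j}{e_j}.$$
The last fraction is in lowest terms, and $e_jf_j>1$. With $t_0=0$ and $d_{s+1}=\infty$, we have $t_j<d_{j+1}$. We define
$$\Phi_\beta=T_s\circ\dots\circ T_1,\qquad T_j=T(t_j,f_j;q_j).$$

Finally, put $m=n/[E{:}F]$ and let $B\cong\mathrm M_m(E)$ be the centralizer of $\beta$. For a hereditary order $\mathfrak b$ in $B$, transfer $\theta$ to the $E$-pure hereditary order lying over $\mathfrak b$, and let $\eta_\mathfrak b$ be its Heisenberg representation. Regard $S_m$ as a space of virtual representations of $B^\times$ through $h_\lambda\mapsto I_\lambda$. Then $g_0(\pi)$ is the unique element of $S_m$ such that
$$\dim g_0(\pi)^{U^1_\mathfrak b}=\text{the multiplicity of }\eta_\mathfrak b\text{ in }\pi,\quad\text{for all }\mathfrak b.$$
Its existence and uniqueness are reproved in §5.

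These multiplicities are the dimensions of the invariants, under unipotent radicals, in the representation $\mathrm{Hom}_{J^1}(\kappa,\pi)$ of $\mathrm{GL}_m(\Bbbk_E)$. Here $\kappa$ is a $\beta$-extension attached to a maximal $\mathfrak b$ ([13] §5). Suppose $\pi$ is the generalized Steinberg representation $\mathrm{St}(\rho,k)$, with $\rho$ cuspidal on $\mathrm{GL}_{l[E:F]}(F)$. The finite group representation is then the generic constituent of $\sigma\times\dots\times\sigma$, for a cuspidal representation $\sigma$ of $\mathrm{GL}_l(\Bbbk_E)$ ([13] §§5, 6). Green's character formula on unipotent classes ([10] Chapter IV) gives
$$g_0(\mathrm{St}(\rho,k))=\tau_l(\epsilon_k),\qquad\text{in particular}\quad g_0(\rho)=p_l.\tag{1.2}$$

## 2. Densities

In this section and the next we work in $\mathrm{GL}_m(F)$. Later, $F$ will be replaced by its finite extensions. Fix a prime element $\varpi$ and a character $\psi$ of $F$ of level one. For $a\in\mathbb R^m$ and $t\in\mathbb R$, put
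$$\mathfrak a_{a,t}=\{X:\ \mathrm{val}(X_{ij})+a_i-a_j\ge t\},\qquad U_{a,t}=1+\mathfrak a_{a,t}\quad(t>0).$$
The subscript $t+$ means strict inequality. Every Moy–Prasad subgroup of positive level is conjugate to some $U_{a,t}$. We give $1+\mathfrak a_{a,t}$ the volume of $\mathfrak a_{a,t}$, with $\mathrm M_m(\mathfrak o_F)$ of volume $1$.

Let $W$ be the space $\Bbbk^m$, graded by $\mathbb R/\mathbb Z$ with the $i$-th basis vector in degree $a_i$. Its *shape* is the function $x(u)=\dim W_u$. Let $G_a$ be its group of graded automorphisms, and $Q(a,t)$ its space of endomorphisms of degree $-t$. Taking leading coefficients identifies $Q(a,t)$ with $\mathfrak a_{a,-t}/\mathfrak a_{a,(-t)+}$. So each $b\in Q(a,t)$ gives a character $\psi_b$ of $U_{a,t}/U_{a,t+}$, and every character arises in this way.

If $(a',t')$ is close to $(a,t)$, then $Q(a',t')\subset Q(a,t)$. Writing $\delta=a'-a$, we put
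$$\mathfrak u=\{b\in Q(a,t):\ b_{ij}=0\text{ unless }\delta_i-\delta_j>t-t'\}.$$

**Definition.** A *density* on an interval $\mathcal I\subset(0,\infty)$ is a family of $G_a$-invariant functions $\mu_{a,t}:Q(a,t)\to\mathbb R$, for $a\in(\mathbb R/\mathbb Z)^m$ and $t\in\mathcal I$. The family must be equivariant under permutations of the basis, and for $(a',t')$ sufficiently close to $(a,t)$ it must satisfy
$$\mu_{a',t'}(b)=\text{the mean of }\mu_{a,t}\text{ over }b+\mathfrak u,\qquad b\in Q(a',t').\tag{2.1}$$
A density is *nilpotent* if each $\mu_{a,t}$ is supported on nilpotent elements. We write $\bar\mu(a,t)$ for the mean of $\mu_{a,t}$ over $Q(a,t)$.

We record some special cases of (2.1). The value $\mu_{a,t'}(0)$ is $\bar\mu(a,t)$ for $t'$ slightly above $t$, and is $\mu_{a,t}(0)$ for $t'$ slightly below $t$. For a flag $\mathcal F$ of graded subspaces of $W$, let $\mathfrak p(\mathcal F)\subset Q(a,t)$ be its stabilizer. Let $\mathfrak n(\mathcal F)$ be the subspace of $\mathfrak p(\mathcal F)$ acting as zero on the successive quotients. Up to $G_a$-conjugacy, $\mathcal F$ is defined by a small vector $\delta$. The means of $\mu_{a,t}$ over $\mathfrak n(\mathcal F)$ and $\mathfrak p(\mathcal F)$ are then $\mu_{a+\delta,t}(0)$ and $\bar\mu(a+\delta,t)$ respectively.

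**Lemma 1.** *Let $\mu$ be a $G_a$-invariant function on $Q(a,t)$, supported on nilpotent elements. If $\mu$ has mean zero over every $\mathfrak n(\mathcal F)$, or over every $\mathfrak p(\mathcal F)$, then $\mu=0$.*

*Proof.* A nilpotent $b$ is determined, up to $G_a$-conjugacy, by the ranks of its powers on the spaces $W_u$. Suppose $\mu\ne0$, and choose $b$ in its support with $\sum_{i\le m}\dim\ker b^i$ maximal. Let $\mathcal F$ be the flag of the $\ker b^i$. Any $b'\in\mathfrak n(\mathcal F)$ has $\ker b'^i\supset\ker b^i$. If $\mu(b')\neq0$, these inclusions are equalities and $b'$ is conjugate to $b$. So the mean over $\mathfrak n(\mathcal F)$ is not zero.

For nilpotent $b$ on a non-zero graded space, the sum of $(-1)^{\text{length}}$ over the $b$-stable graded flags is the Möbius function of the lattice of graded submodules. It is non-zero exactly when the module is semisimple, that is, when $b=0$. Apply this to each quotient of $\mathcal F$. On nilpotent elements, the characteristic function of $\mathfrak n(\mathcal F)$ is thus a linear combination of those of the spaces $\mathfrak p(\mathcal F')$. So the second hypothesis implies the first. ∎

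For an admissible representation $\pi$, let $n_\pi(a,t,b)$ be the multiplicity of $\psi_b$ in $\pi$, and put $\mu_\pi=\mathrm{vol}(U_{a,t})\,n_\pi$. This is a density on $(0,\infty)$. Indeed, $U_{a,t+}\subset U_{a',t'}\subset U_{a,t}$, and $b+\mathfrak u$ parametrizes the extensions of $\psi_b$ from $U_{a',t'}$ to $U_{a,t}$. By linearity we obtain $n_\xi$ and $\mu_\xi$ for $\xi\in S_m$.

For shapes $x$, $y$, put
$$\langle x,y\rangle=\sum_{0<r\le t}\sum_u x(u)y(u-r),$$
and let $\langle x,y\rangle^\circ$ be the same sum over $0<r<t$. Mackey's formula gives
$$n_{\pi_1\times\pi_2}(a,t,b)=\sum_{W'}q^{\langle x'',x'\rangle^\circ}\,n_{\pi_1}(b|_{W'})\,n_{\pi_2}(b|_{W/W'}).\tag{2.2}$$
Here $W'$ runs over the $b$-stable graded subspaces of the appropriate dimension, and $x'$, $x''$ are the shapes of $W'$ and $W/W'$. To see this, note that the graded subspaces index $P\backslash\mathrm{GL}_m(F)/U_{a,0+}$. Each such double coset splits into $q^{\langle x'',x'\rangle^\circ}$ double cosets for $U_{a,t}$, and $U_{a,0+}$ fixes $\psi_b$.

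Hence $n_{h_\lambda}(a,t,b)$ is a sum of positive terms, one for each graded flag $\mathcal F$ with quotients of dimensions $\lambda_i$ such that $b\in\mathfrak n(\mathcal F)$. In particular, every $\mu_\xi$ is nilpotent. Comparing the terms at $t$ and $t+1$, we also get
$$n_{\nabla_q\xi}(a,t+1,b)=q^{\binom m2}n_\xi(a,t,b).\tag{2.3}$$

**Proposition 1.**

1. *On any interval $\mathcal I$ of positive length, $\xi\mapsto\mu_\xi$ is a bijection from $S_m$ to the space of nilpotent densities.*
2. *For any fixed $t\ge0$, an element $\xi\in S_m$ is determined by the numbers $\dim\xi^{U_{a,t+}}$.*

*Proof.* The function $\mu_{h_\lambda}$ is positive on elements whose Jordan type is the transpose of $\lambda$, and vanishes on types not dominated by that one. All Jordan types occur at each level $t$. So the $\mu_{h_\lambda}$ are linearly independent at each single level. Part (2) follows for $t>0$ from Lemma 1, applied to the spaces $\mathfrak p(\mathcal F)$. The case $t=0$ then follows from (2.3).

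It remains to bound the dimension of the space of nilpotent densities by the number of partitions of $m$. Let $b_\lambda$ be the Jordan matrix of type $\lambda$. Let $X_\lambda$ be the convex set of $(a,t)\in\mathbb R^m\times\mathcal I$ such that $a_i-a_j=-t$ whenever $(b_\lambda)_{ij}\ne0$. Any nilpotent element of any $Q(a,t)$ is equivalent to some $b_\lambda$ at a point of $X_\lambda$. Let $\mu$ be a nilpotent density such that, for each $\lambda$, $\mu_{a,t}(b_\lambda)=0$ at one chosen point of $X_\lambda$. We show that $\mu=0$.

By induction, we may assume that $\mu$ vanishes on all types strictly dominating $\lambda$. Take $(a',t')\in X_\lambda$ close to $(a,t)\in X_\lambda$, and $b\in b_\lambda+\mathfrak u$. For the grading by $\delta$, the element $b_\lambda$ is the lowest term of $b$. So the rank of $b^i$ on each $W_u$ is at least that of $b_\lambda^i$. Thus either $b$ is conjugate to $b_\lambda$ or $\mu_{a,t}(b)=0$. By (2.1), $\mu_{a',t'}(b_\lambda)$ is a positive multiple of $\mu_{a,t}(b_\lambda)$. The vanishing of this value is therefore a locally constant condition on the connected set $X_\lambda$. ∎

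## 3. Balanced shapes

Fix $t>0$. For a shape $x$, let $|x|=\sum x(u)$ and
$$x!=\prod_u\prod_{i=1}^{x(u)}(q^i-1),\qquad \zeta(x)=\prod_u\prod_{i=1}^{x(u)}(1-q^{-i}).$$
For $\xi\in S_m$ and $a$ of shape $x$, put $\nu_\xi(x)=q^{-\langle x,x\rangle}\dim\xi^{U_{a,t+}}/x!$. The volume of $U_{a,t+}$ is $q^{-(m^2+\sum x(u)^2)/2-\langle x,x\rangle}$, so
$$\bar\mu_\xi(a,t)=q^{-\binom m2}\zeta(x)\,\nu_\xi(x).\tag{3.1}$$
Summing (2.2) over $b$, we find
$$\nu_{\xi\xi'}(x)=\sum_{x'+x''=x}q^{-\langle x',x''\rangle}\nu_\xi(x')\nu_{\xi'}(x''),\qquad \nu_{h_m}(x)=q^{-\langle x,x\rangle}/x!.\tag{3.2}$$

Now let $t=d/e$ in lowest terms. Call a shape *balanced* if it is invariant under translation by $1/e$. If $x'$ is balanced, then $\langle x',x''\rangle=t|x'||x''|$. Take variables $z_u$, for $u\in\mathbb R/\mathbb Z$, and form the formal sum
$$Z_t(\xi)=q^{tm^2/2}\sum_x\nu_\xi(x)z^x.$$
By (3.2), $Z_t(\xi\xi')=Z_t(\xi)Z_t(\xi')$ whenever $\nu_\xi$ is supported on balanced shapes. The balanced monomials are the monomials in the elements $y_v=\prod_{eu=v}z_u$.

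**Proposition 2.** *We have $Z_t(P^t_k)=q^{k(1-e-d)/2}(q^k-1)^{-1}\sum_v y_v^k$.*

*Proof.* Put $D_n=q^{\sum_{i\le n}\lfloor it\rfloor}\Delta_n^t$ and $\omega(x)=q^{-|x|}/\zeta(x)=\prod_uq^{\binom{x(u)}2}/x!$. We first show, for any real $t>0$, that $\nu_{D_n}=\omega$ on shapes of size $n$.

Put $L=\lfloor nt\rfloor$. Removing the last part of a composition gives $\sum_{k=0}^n(-q^{L})^kh_kD_{n-k}=0$. By induction and (3.2), it is enough to prove the vanishing of
$$\sum_{x'+x''=x}(-q^L)^{|x'|}q^{-\langle x',x\rangle}\frac{\omega(x'')}{x'!}=\frac1{x!}\prod_u\prod_{j=0}^{x(u)-1}\big(q^j-q^{L-N(u)}\big).$$
Here $N(u)=\sum_{0<r\le t}x(u-r)$, and the equality is the $q$-binomial theorem.

List the points of $x$, lifted to $\mathbb R$, as a weakly increasing sequence with $a_{i+n}=a_i+1$. The numbers $N(u)+j$ are the cardinalities of the sets $\{i'<i:a_{i'}\ge a_i-t\}$. So we need an index $i$ with
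$$a_i-a_{i-L}\le t<a_i-a_{i-L-1}.$$
Over a period, the outer terms have means $L/n\le t$ and $(L+1)/n>t$. The left inequality therefore holds for some $i$. If it holds for $i$ and the right one fails, then it holds for $i-1$. So if no index satisfied both, the right one would fail for all $i$, contrary to the value of its mean. This proves the claim.

Let $D_n^-$ be the value of $D_n$ at $t-\varepsilon$. By the claim at $t-\varepsilon$ and (3.1), the value of $\mu_{D_n^-}$ at $(a,t,0)$ is $C=q^{-\binom n2-n}$ for every $a$. Lemma 1 shows that this density at $(a,t)$ is $C$ times the characteristic function of the nilpotent set $Q^{\rm nil}\subset Q=Q(a,t)$. So, at level $t$, we have $\nu_{D_n^-}(x)=\omega(x)|Q^{\rm nil}|/|Q|$.

Next, $\omega(x)=q^{-|x|+\chi(x)}|Q|/|G_a|$, where $\chi(x)=\frac12\sum_u(x(u)-x(u-t))^2$. Adding a balanced shape to $x$ does not change $\chi(x)$. Invertible elements of $Q$ exist only for balanced shapes, and then there are $|G_a|$ of them. Splitting each element of $Q$ into its invertible and nilpotent parts, we obtain
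$$\omega(x)=\sum_{x'+x''=x,\ x'\text{ balanced}}q^{-|x'|}\,\nu_{D^-_{|x''|}}(x'').\tag{3.3}$$

For $n=ke$, we have $\sum_{i\le n}\lfloor it\rfloor=tn^2/2+k(d-e+1)/2$, and the corresponding sum at $t-\varepsilon$ is smaller by $k$. Write the right side of (1.1) as $\sum R_kY^k$, and put $c=q^{-(d+e+1)/2}$. By induction on $k$, (3.3) says that $Z_t(R_k)$ is $c^k$ times the sum of the balanced monomials of degree $ke$. Thus $\sum Z_t(R_k)Y^k=\prod_v(1-cy_vY)^{-1}$. Taking logarithms finishes the proof. ∎

Now take $f\ge1$ and $T=T(t,f;q)$. Primes will refer to a local field with residue field $\Bbbk'$ of order $q^f$, at the integer level $d$. Proposition 2 applies there too, with $e=1$. Comparing on the generators $\nabla^d_{q^f}p_k$, we get
$$Z_t(T\xi')=q^{(f-ef)m'/2}\,Z'_d(\xi')\big|_{z_v=y_v^f},\qquad \xi'\in S_{m'}.\tag{3.4}$$
In particular, $T$ is injective, by Proposition 1(2).

Let $\varphi\ne X$ be a monic irreducible polynomial of degree $f$ in $\Bbbk[X]$. Say that $b\in Q(a,t)$ is *$\varphi$-primary* if $\varphi(b^e)$ is nilpotent. Such a $b$ is invertible. So $(W,b)$ is determined by the action of $b^e$ on one space $W_u$ for each class of $u$ modulo $1/e$. The completion of $\Bbbk[X]$ at $\varphi$ is a power series ring over $\Bbbk'$. The category of $\varphi$-primary pairs $(W,b)$ is therefore equivalent to that of graded $\Bbbk'$-spaces with a nilpotent endomorphism of degree $0$. Shapes correspond by
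$$x(u)=f\,x'(eu).$$

For $\xi'\in S_{m'}$, we carry the level $d$ part of $\mu'_{\xi'}$ across this equivalence and extend it by zero. This gives a family of functions $\mu^\varphi_{\xi'}$ on the spaces $Q(a,t)$, with $m=efm'$.

For a balanced shape, $|Q|/|G_a|=1/\zeta(x)$. So the mean of an invariant function $\mu$, divided by $\zeta(x)$, is $\sum\mu(b)/|\mathrm{Aut}\,b|$, summed over isomorphism classes. The equivalence preserves this sum. By (3.1) and (3.4),
$$\bar\mu^\varphi_{\xi'}(a)=C\,\bar\mu_{T\xi'}(a,t),\tag{3.5}$$
where $C>0$ is independent of $a$ and $\xi'$.

## 4. The densities attached to a simple character

We return to $\theta$ and the elements $\gamma_j$ of §1. Choose an $E_0$-basis of $V=F^n$ that splits the lattice chain of $\mathfrak a$. For $j\ge1$, choose an $E_j$-basis of $E_{j-1}$ that splits its chain of ideals. Then $V$ has an $E_j$-basis for every $j$.

Fix $j$. We apply §2 to the centralizer $B_j^\times$ of $\gamma_j$, so that levels are normalized by the valuation of $E_j$. A point $a$ defines a lattice function on $V$. It thus gives a filtration $\mathfrak A_{a,t}$ of $\mathrm{End}_F(V)$, meeting $B_j$ in $\mathfrak a_{a,t}$. A point $a'$ for $E_{j-1}$ gives a point $\iota(a')$ for $E_j$, of shape $f_jx'(e_ju)$. We write $a_0$ for the point defined by $\mathfrak a$.

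A rational point $a$ is a lattice sequence. It has groups $H_a=H^1(\gamma_j,a)\subset J_a=J^1(\gamma_j,a)$ and simple characters, as in [3] Chapter 3 and [14] §2. We put $H_{a,t}=H_a\cap(1+\mathfrak A_{a,t})$, so that $H_{a,t}\cap B_j^\times=U_{a,t}$.

Unwinding the definitions, $H_a-1$ is a sum over $i\ge j$ of lattices $B_i\cap\mathfrak A_{a,r_i+}$, with numbers $r_i\geq 0$ independent of $a$. The lattice $J_a-1$ is the intersection of $\mathfrak A_{a,0+}$ with the sum of the $B_i\cap\mathfrak A_{a,r_i}$. Hence, for $(a',t')$ close to $(a,t)$,
$$H_{a,t+}\subset H_{a',t'+}\subset H_{a',t'}\subset J_a\cap(1+\mathfrak A_{a,t}).\tag{4.1}$$

Let $\theta^j_a$ be a family of simple characters of the groups $H_a$, related by transfer. Let $0<t<d_{j+1}$. An *extension* at $(a,t)$ is a character $\chi$ of $H_{a,t}$ which agrees with $\theta_a^j$ on $H_{a,t+}$. Its *residue* is the element $b\in Q(a,t)$ such that $\chi=\theta^j_a\psi_b$ on $U_{a,t}$. Every $b$ is a residue. We need the following standard facts.

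**(A)** The family $\theta_a^j$ is equivariant under $B_j^\times$, and any two of its members agree where both are defined. We have $[J_a,J_a]\subset H_a$, and the pairing $\theta^j_a([x,y])$ on $J_a/H_a$ is non-degenerate. See [3] (3.4.1), (3.6.1) and [14] §2.

**(B)** Extensions at $(a,t)$ with the same residue are conjugate in $G$. Indeed, if $z\in\mathfrak A_{a,d_{j+1}-t}$ and $[\gamma_j,z]\in\mathfrak A_{a,-t}$, then conjugation by $1+z$ multiplies an extension by $\psi_{[\gamma_j,z]}$. These twists are exactly the ones that preserve the residue. See [3] (1.4.10), (8.1.12) and [15] Lemma 4.5.

**(C)** If extensions at $(a,t)$ and $(a_0,t)$ intertwine in $G$, then their residues, viewed as cosets in $B_j$, have $B_j^\times$-conjugates that meet. Indeed, the characters of $H_{a,t+}$ and $H_{a_0,t+}$ have intertwining $\Omega_aB_j^\times\Omega_{a_0}$, where $\Omega_a$ is generated by a subgroup of $J_a$ and the elements $1+z$ of (B). See [3] (3.3.2), and [16] §5.2 or [9] Proposition 9.3 for two lattice sequences. The groups $\Omega$ preserve residues, and the assertion follows on restricting to $B_j^\times$.

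**(D)** Take for $\theta^0$ the transfers of $\theta$. The later families can be chosen as follows. For $j\ge1$ and $a=\iota(a')$, the group $H_{a',d_j}$ for $\gamma_{j-1}$ equals the group $H_{a,t_j}$ for $\gamma_j$. On it, $\theta^{j-1}_{a'}=\theta_a^j\,\psi_{\gamma_{j-1}-\gamma_j}$. The residue $\bar c$ of this extension is block diagonal with respect to the chosen $E_{j-1}$-lines. Each block is a simple $\varphi_j$-primary object, for one polynomial $\varphi_j$ of degree $f_j$. This restates the definition of simple characters ([3] (3.2.3), (3.3.21)), together with the fact that the derived stratum is equivalent to a simple stratum with invariants $e_j$, $f_j$ ([3] (2.4.1), (2.2.8)).

All these groups and characters are constant on the facets of a locally finite rational hyperplane arrangement in the space of pairs $(a,t)$. They therefore make sense at all real points.

Let $\pi$ be an irreducible representation of $G$ containing $\theta$. Using one Haar measure on $G$, set
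$$\mu^j_{a,t}(b)=\mathrm{vol}(H_{a,t})\dim\mathrm{Hom}_{H_{a,t}}(\chi,\pi),$$
where $\chi$ is any extension with residue $b$. This is well defined by (B).

**Proposition 3.** *The family $\mu^j$ is a density on $(0,d_{j+1})$, and is nilpotent on $(t_j,d_{j+1})$. If $j\ge1$, the functions $\mu^j_{a,t_j}$ are supported on $\varphi_j$-primary elements.*

*Proof.* The invariance conditions follow from (A). We prove (2.1). Let $\chi'$ be an extension at $(a',t')$ with residue $b$. Put $H'=H_{a',t'}$ and $H''=H'\cap H_a$. By (4.1) and (A), $\chi'$ agrees with $\theta_a^j$ on $H_{a,t+}$.

For $x\in J_a$ and $h\in H'$, the commutator $[x,h]$ lies in $H_a\cap(1+\mathfrak A_{a,t+})=H_{a,t+}$. So $x$ normalizes $H'$, and multiplies $\chi'$ by the character $h\mapsto\theta_a^j([x,h])$. The group $H'/H''$ embeds in $J_a/H_a$, so every character of $H'/H''$ arises in this way. Thus all the characters of $H'$ extending $\chi'|_{H''}$ are conjugate, and
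$$\mu^j_{a',t'}(b)=\mathrm{vol}(H'')\dim\mathrm{Hom}_{H''}(\chi',\pi).$$

We have $H_{a,t+}\subset H''\subset H_{a,t}$. The right side is therefore the mean of $\mathrm{vol}(H_{a,t})\dim\mathrm{Hom}(\chi,\pi)$ over the characters $\chi$ of $H_{a,t}$ extending $\chi'|_{H''}$. Since $H''\cap U_{a,t}=U_{a',t'}$, their residues are equidistributed in $b+\mathfrak u$. This is (2.1).

By (D) and induction on $j$, the representation $\pi$ contains an extension at $(a_0,t)$ whose residue $b_0$ is $0$ if $t>t_j$, and is $\bar c$ if $t=t_j$. Suppose $\mu^j_{a,t}(b)\ne0$. If $t$ is irrational, every element of $Q(a,t)$ is nilpotent. So let $t=d/e$. Two characters occurring in $\pi$ intertwine, so (C) gives an element $y$ in the coset $b$ and in a conjugate of the coset $b_0$. The characteristic polynomials of $b^e$ and $b_0^e$ are both the reduction of that of $\varpi_{E_j}^dy^e$. The assertions about supports follow. ∎

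## 5. The Germ Theorem

We prove the Germ Theorem. By Propositions 1 and 3, there are unique elements $\xi_j\in S$ such that
$$\mu^j=\mu_{\xi_j}\quad\text{on }(t_j,d_{j+1}),$$
the right side being formed over $E_j$. Below, the letter $C$ denotes positive constants independent of $\pi$.

Let $a$ be the lattice chain of a hereditary order $\mathfrak b$ in $B_0$, and let $t$ be small. Since $(\dim\eta_\mathfrak b)^2=(J_a:H_a)$, the value $\mu^0_{a,t}(0)$ is $\mathrm{vol}(J_a)/\dim\eta_\mathfrak b$ times the multiplicity of $\eta_\mathfrak b$ in $\pi$. By [3] (5.1.2), we have $\mathrm{vol}(J_a)/\dim\eta_\mathfrak b=C\,\mathrm{vol}(U_\mathfrak b^1)$, with $C$ independent of $\mathfrak b$. So $g_0(\pi)$ exists and $\xi_0=Cg_0(\pi)$. It is unique by Proposition 1(2).

Next, let $j\ge1$ and $\varphi=\varphi_j$. We claim that
$$\mu^j_{a,t_j}=\mu^\varphi_{\xi_{j-1}}\quad\text{on }Q(a,t_j).\tag{5.1}$$
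Both sides are supported on $\varphi$-primary elements, so we may take $a=\iota(a')$. Under the equivalence of §3, the left side becomes an invariant function $\mu'$ on $Q(a',d_j)$, with nilpotent support. By Lemma 1, it is enough to show that $\mu'$ and $\mu_{\xi_{j-1}}$ have the same mean over $\mathfrak n(\mathcal F')$, for the flag $\mathcal F'$ defined by a small vector $\delta$.

For $t'$ slightly below $d_j$, the second mean is
$$\mu_{\xi_{j-1};\,a'+\delta,\,d_j}(0)=\mu^{j-1}_{a'+\delta,\,t'}(0)=\mu^j_{\iota(a'+\delta),\,t_j}(\bar c),$$
the last equality being (D). By (2.1), this is the mean of $\mu^j_{a,t_j}$ over $\bar c+\mathfrak n(\mathcal F)$, where $\mathcal F$ corresponds to $\mathcal F'$.

Build an element of $\bar c+\mathfrak n(\mathcal F)$ one step of the flag at a time. Each new off-diagonal block ranges over a vector space which maps linearly onto the relevant group $\mathrm{Ext}^1$. So the isomorphism class of a random element is that of a random iterated extension of prescribed semisimple objects. The same description applies to $\mathfrak n(\mathcal F')$, and the equivalence of categories matches the two. The mean is therefore that of $\mu'$ over $\mathfrak n(\mathcal F')$. This proves (5.1).

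The densities $\mu^j$ and $\mu_{\xi_j}$ agree just above $t_j$, so they have the same means at level $t_j$. By (5.1), (3.5) and Proposition 1(2), we get
$$\xi_j=C\,T_j\xi_{j-1}.$$
Hence $\xi_s=C\,\Phi_\beta(g_0(\pi))$.

At the last stage, $E_s=F$ and $H_{a,t}=U_{a,t}$. The depth of $\pi$ is the normalized level of $\beta$, which is at least $t_s$. For $t$ greater than the depth, $\theta_a^s$ is trivial on $U_{a,t}$. With the Haar measure of §2, we thus have $\mu_\pi=\mu^s=\mu_{\xi_s}$ for all such $t$. Taking $t$ large, Proposition 1(2) gives $\xi_s=g(\pi)$. This proves the assertion about fixed vectors.

It remains to find $C$. The construction depends only on the transfers of $\theta$, so we may compute $C$ from a cuspidal $\pi$ of the same endo-class. Such a $\pi$ has a unique Whittaker model, so $w(g(\pi))=1$ by [6] Theorem 1.6. By (1.2), $w(\Phi_\beta g_0(\pi))=w(p_m)=1$. Therefore $C=1$. ∎

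Let $Z(\rho,k)$ be the Zelevinsky representation of the segment of length $k$ based on $\rho$.

**Corollary 1.** *Let $\rho$ be an irreducible cuspidal representation of $\mathrm{GL}_{l[E:F]}(F)$ with the endo-class of $\theta$. Then*
$$g(\rho)=\Phi_\beta(p_l),\qquad g(\mathrm{St}(\rho,k))=\Phi_\beta\tau_l(\epsilon_k),\qquad g(Z(\rho,k))=\Phi_\beta\tau_l(h_k).$$

*Proof.* These representations contain a transfer of $\theta$, by the Type Theorem. The first two formulas follow from (1.2). In the Grothendieck group, $\sum_i(-1)^iZ(\rho,i)\times\mathrm{St}(\rho,k-i)=0$, with suitable unramified twists of the factors [18]. Germs are insensitive to twisting, so the third formula follows. ∎

**Examples.** A simple cuspidal representation of $G$ has $s=1$, $t_1=1/n$ and $f_1=1$. Its germ is
$$\sum_\alpha(-1)^{n-l}\,\frac{q^{\alpha_l}-1}{q-1}\,h_{\alpha_1}\cdots h_{\alpha_l}.$$
A cuspidal representation of $\mathrm{GL}_4(F)$ with $t_1=t_2=1/2$ is totally wild when $q$ is even. Its germ is
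$$h_1^4-2(q+1)h_1^2h_2+q(q+1)h_2^2+(q+1)^2h_1h_3-q(q+1)(q^2+1)h_4 .$$

Through [6] Theorem 1.7, Corollary 1 also gives the germs of the discrete series of all inner forms of $G$.

## 6. The Dimension Theorem

For $t\ge0$, write $\xi\ge_t\xi'$ if $\mu_\xi\ge\mu_{\xi'}$ at all levels greater than $t$. By (2.2), products of elements $\ge_t0$ are again $\ge_t0$. By (2.3), $\xi\ge_t0$ if and only if $\nabla_q\xi\ge_{t+1}0$.

**Lemma 2.** *Suppose that, for every $a$, the density $\mu_\xi$ is non-negative at all $(a',t')$ close to $(a,t)$ with $t'>t$. Then $\xi\ge_t0$.*

*Proof.* By compactness of $(\mathbb R/\mathbb Z)^m$, we have $\mu_\xi\ge0$ on some interval $(t,t^*)$. Suppose the largest such $t^*$ is finite. Take $b=b_\lambda$ at a point $(a,t^*)\in X_\lambda$. Put $t'=t^*-\varepsilon$ and $\delta_i=-\varepsilon k_i$, where $k_i$ is the least integer such that $b^{k_i}$ kills the $i$-th basis vector.

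Then $\mathfrak u$ lowers the flag of the $\ker b^k$ by at least two steps. All elements of $b+\mathfrak u$ thus have the same flag of kernels as $b$, and are conjugate to $b$. So $\mu_{\xi;a,t^*}(b)=\mu_{\xi;a',t'}(b)\ge0$. By (2.1) and compactness, non-negativity extends beyond $t^*$, a contradiction. ∎

In the next two lemmas, $T=T(t,f;q)$ with $t=d/e$ and $N=ef>1$. We fix $\varphi$ as in §3.

**Lemma 3.** *There is a constant $C>0$, depending only on the degree of $\xi'$, with the following property. For $t'>t$, relation (2.1) holds with $C\mu^\varphi_{\xi'}$ at level $t$ and $\mu_{T\xi'}$ at level $t'$. In particular, if $\mu'_{\xi'}\ge0$ at level $d$, then $T\xi'\ge_t0$.*

*Proof.* Let $\beta$ be a root of a lift of $\varphi(\varpi^dX^e)$. It is minimal over $F$, with $s=1$, $\varphi_1=\varphi$ and $\Phi_\beta=T$. Fix a simple character attached to $\beta$. For irreducible $\pi$ of this endo-class, the first assertion holds with $\xi'=g_0(\pi)$, by Proposition 3 and (5.1).

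The assertion is linear in $\xi'$. By the Type Theorem, we may sum it over the composition factors of a product of cuspidal representations of this endo-class. Since $g$ is multiplicative and $T$ is injective, this gives the assertion for every monomial in the $p_k$. These monomials span $S$. The last statement follows from Lemma 2. ∎

**Lemma 4.** *For all $k\ge1$, we have $h_k^N\ge_tT(h_k)$.*

*Proof.* Put $m=Nk$. At level $t$, we compare $\mu^+=C\mu^\varphi_{h_k}$ with the non-negative function $\mu^-=\mu_{h_k^N}$. By Lemmas 2 and 3, it is enough to show that the mean of $\mu^+$ over $b_0+\mathfrak u$ is at most that of $\mu^-$, whenever $t'>t$ and $b_0\in Q(a',t')$.

The function $\mu^+$ is supported on the elements $b$ with $\varphi(b^e)=0$. So we may assume that $x(u)=fx'(eu)$, and these elements then form one orbit. Put $\Sigma=\sum_vx'(v)^2$. We first show that
$$\mu^+(b)=\mu^-(b^\flat)=q^{-(m^2+tm^2+tNk^2-f\Sigma)/2}\tag{6.1}$$
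for such $b$, and for every $b^\flat\in Q(a,t)$ with $k$ nilpotent Jordan blocks of size $N$.

The mean of $\mu^+$ is $\bar\mu_{Th_k}(a,t)$. So (3.1) gives $\mu^+(b)=|\mathrm{Aut}\,b|\,q^{-\binom m2}\nu_{Th_k}(x)$. With $x'!$ formed using $q^f$, we have $|\mathrm{Aut}\,b|=x'!\,q^{f(\Sigma-k)/2}$. By (3.2) and (3.4),
$$\nu_{Th_k}(x)=q^{(-tm^2+fk-m-tNk^2)/2}/x'!.$$
This gives the stated value of $\mu^+(b)$.

Only the flag of kernels contributes to $\mu^-(b^\flat)$. Its quotients have shapes $x_i(u)=x_1(u-(i-1)t)$. Since $\sum x(u)^2=Nf\Sigma$, formula (2.2) gives
$$\log_q\mu^-(b^\flat)=-\tfrac12(m^2+Nf\Sigma)-\sum_{i\le j}\langle x_i,x_j\rangle^\circ .$$
Here $\langle x_i,x_j\rangle^\circ=A_{j-i}$, where $A_l$ is the sum of $\sum_ux_1(u)x_1(u-r)$ over $lt<r<(l+1)t$. As $Nt$ is an integer, we have $A_l=A_{N-1-l}$ and $\sum_{l<N}A_l=tNk^2-f\Sigma$. So $\sum_{i\le j}A_{j-i}=\frac12(N+1)(tNk^2-f\Sigma)$, and (6.1) follows.

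It remains to construct an injection $b\mapsto b^\flat$ which preserves the cosets of $\mathfrak u$. We use pole placement, a device from linear control theory. Order the basis of $W$ so that $\delta$ decreases. Since $t'>t$, the space $\mathfrak u$ contains every upper triangular element of $Q(a,t)$.

Let $\varphi(b^e)=0$ and put $\chi(X)=\varphi(X^e)$. Each non-zero homogeneous vector generates a simple graded module of dimension $N$. Inductively, let $v_i$ be the first basis vector outside $M_1+\dots+M_{i-1}$, and put $M_i=\Bbbk[b]v_i$. Then $W=M_1\oplus\dots\oplus M_k$. For a linear form $\ell$ on $M_i$, the operator $b+v_i\otimes\ell$ on $M_i$ has $v_i$ as a cyclic vector. Its characteristic polynomial is
$$\chi(X)-\sum_{r=0}^{N-1}\ell(b^rv_i)\,\chi_r(X),$$
where $\chi_r$ is the polynomial part of $\chi/X^{r+1}$. So each monic polynomial of degree $N$ arises from exactly one $\ell$.

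Let $\ell_i$ give the polynomial $X^N$. Since $\chi$ is a polynomial in $X^e$, we have $\ell_i(b^rv_i)=0$ unless $e$ divides $r+1$. Thus $v_i\otimes\ell_i$ has degree $-t$. Extend $\ell_i$ by zero on the other summands. It then kills all basis vectors preceding $v_i$, so $v_i\otimes\ell_i$ is upper triangular. The element
$$b^\flat=b+\sum_iv_i\otimes\ell_i$$
lies in $b+\mathfrak u$ and has the required Jordan type. Applied to $b^\flat$, the same inductive procedure returns the same $v_i$ and $M_i$. The uniqueness of $\ell$ then recovers $b$ from $b^\flat$. ∎

We now prove the Dimension Theorem. The representation $\pi$ is a subquotient of a product of representations $Z(\rho_i,k_i)$. By (2.2) with $b=0$, it is enough to treat $\pi=Z(\rho,k)$.

In the notation of Corollary 1, put $\xi_j=T_j\cdots T_1\tau_l(h_k)$ and $N_j=l\,e_1f_1\cdots e_jf_j$. We show that, over $E_j$,
$$h_k^{N_j}\ge_{t_j}\xi_j.\tag{6.2}$$
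For $j=0$ and $l=1$ there is nothing to prove. For $j=0$ and $l>1$, apply Lemma 4 to $T(1,l;q_0)=\nabla_{q_0}\tau_l\nabla^{-1}_{q_0^l}$. This gives $\nabla_{q_0}(h_k^l-\tau_lh_k)\ge_10$, which is equivalent to (6.2).

Suppose (6.2) holds for $j-1$. Since $d_j>t_{j-1}$, Lemma 3 gives $T_j(h_k)^{N_{j-1}}\ge_{t_j}\xi_j$. By Lemmas 3 and 4, we have $h_k^{e_jf_j}\ge_{t_j}T_j(h_k)\ge_{t_j}0$. Taking powers gives (6.2) for $j$.

Now $\xi_s=g(\pi)$ and $h_k^{N_s}=h_{\lambda(\pi)}$. If $t$ exceeds the depth of $\pi$, then $t>t_s$, and the Germ Theorem gives
$$\dim\pi^{U_{a,t}}=\dim\xi_s^{U_{a,t}}\le\dim I_{\lambda(\pi)}^{U_{a,t}}.$$
If $t$ does not exceed the depth, then $\pi^{U_{a,t}}=0$. ∎

By Corollary 1, the germ of a cuspidal representation depends only on $q$ and a list of numbers, whether the ramification is tame or wild. Conversely, the germ determines that list.

**Corollary 2.** *Two irreducible cuspidal representations of $G$ have isomorphic restrictions to some open subgroup if and only if they have the same sequence of invariants $(t_j,f_j)_{1\le j\le s}$.*

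*Proof.* Put $\xi_j=T_j\cdots T_1(p_m)$. We must recover the sequence from $\xi_s$. For $t_j<t\le d_{j+1}$, §5 shows that $\mu_{\xi_j}$ is non-negative at level $t$ and positive at $(a_0,t,0)$. By (2.1), $\bar\mu_{\xi_j}(a,t)>0$ on an open set of points $a$.

If $j\ge1$, then (3.4) shows that $\bar\mu_{\xi_j}(\cdot,t_j)$ is supported on the shapes $f_jx'(e_ju)$, which form a nowhere dense set. By the previous paragraph, applied to $j-1$, some $x'$ with all values at most $1$ occurs.

So $j\ge1$ exactly when the support of $\bar\mu_{\xi_j}(\cdot,t)$ is nowhere dense for some $t\in(0,d_{j+1})$. In that case $t_j$ is the largest such $t$, and $f_j$ is the least non-zero value of a shape in that support. As $T_j$ is injective, we then know $\xi_{j-1}$, $q_{j-1}$ and $d_j$. The result follows by descending induction. ∎
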